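\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Volume entropy and a characterization of the complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M^m$ be a complete K\"ahler manifold with $Ric_M\geq -2(m+1)$. We prove
that its volume entropy is at most $2m$. In fact, the Bishop--Gromov
inequality with model space $\CH^m$ holds up to a dimensional constant. If $M$
is the universal cover of a compact K\"ahler manifold and its entropy equals
$2m$, then $M$ is holomorphically isometric to $\CH^m$.
\end{abstract}

\section{Introduction}

A lower bound for the Ricci curvature of a complete noncompact manifold $N^n$
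controls both the bottom of its spectrum $\lambda_1(N)$ and its volume entropy
\[
h(N)=\limsup_{R\to\infty}\frac{\log V_x(R)}{R},
\]
where $V_x(R)$ is the volume of the geodesic ball $B_x(R)$. The two invariants
are related by $\lambda_1\leq h^2/4$. If $Ric_N\geq-(n-1)$, then $h\leq n-1$ by
Bishop's theorem and $\lambda_1\leq (n-1)^2/4$ by Cheng's theorem \cite{C}. Among
universal covers of compact manifolds, only $\mathbb{H}^n$ attains either
bound. This was shown by X.~Wang \cite{W} for $\lambda_1$ and by Ledrappier and
X.~Wang \cite{Le-W} for $h$; see also \cite{Liu1}.

For K\"ahler manifolds of complex dimension $m\geq2$ these bounds are not
sharp. The natural model is $\CH^m$, with holomorphic sectional curvature $-4$,
for which $Ric=-2(m+1)$, $\lambda_1=m^2$ and $h=2m$. When the
\emph{bisectional} curvature is bounded below by that of the model, Li and
J.~Wang \cite{L-W1} proved Laplacian and volume comparison theorems, and
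Ledrappier and X.~Wang \cite{Le-W} settled the equality case of $h\leq 2m$ for
covers of compact manifolds.

Less is known if one assumes only $Ric\geq-2(m+1)$. Munteanu proved that
$\lambda_1\leq m^2$ in \cite{M1}. In \cite{M2} he proved that the universal
cover of a compact K\"ahler manifold with this Ricci bound and with
$\lambda_1=m^2$ is $\CH^m$, and he pointed out that the inequality $h\leq 2m$
was open. Bishop's theorem only gives $h\leq\sqrt{4m^2+2m-2}$. G.~Liu
\cite{Liu2} lowered this bound by a small dimensional constant, and he also
showed that the pointwise Laplacian comparison with complex space forms can
fail under a Ricci bound. Later Munteanu and L.~Wang \cite{M-W} obtained the
sharp bound for the bottom of the spectrum of the $p$-Laplacian in the range
$p\leq 2m+4$.

In this paper we prove the sharp entropy bound and determine its equality case.
All manifolds are connected, and $m\geq 2$.

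\begin{theorem}\label{T1}
Let $M^m$ be a complete K\"ahler manifold with $Ric_M\geq-2(m+1)$. Then
$h(M)\leq 2m$. Suppose in addition that $M$ admits a cocompact group of
holomorphic isometries, as is the case for the universal cover of a compact
K\"ahler manifold. Then $h(M)=2m$ if and only if $M$ is holomorphically
isometric to $\CH^m$.
\end{theorem}

Since $\lambda_1\leq h^2/4$, this contains the main theorem of \cite{M2}. It
also replaces bisectional curvature by Ricci curvature in the K\"ahler theorem
of \cite{Le-W}. The equality statement needs some hypothesis such as
cocompactness, since the quotient of $\CH^m$ by a cyclic loxodromic group also
has $h=2m$.

The inequality comes from a more precise estimate. Recall that a ball of radius
$r$ in $\CH^m$ has volume $\frac{\pi^m}{m!}\sinh^{2m}r$.

\begin{theorem}\label{T2}
Let $M^m$ be a complete K\"ahler manifold with $Ric_M\geq-2(m+1)$. Then for all
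$x\in M$ and $0<r\leq R$,
\[
\frac{V_x(R)}{V_x(r)}\leq C(m)\left(\frac{\sinh R}{\sinh r}\right)^{2m}.
\]
\end{theorem}

Let $\lambda_{1,p}(M)$ be the infimum of $\int|\nabla f|^p/\int|f|^p$ over
nonzero $f\in C_0^\infty(M)$. Truncations of $e^{-s\,d(x,\cdot)/p}$ with $s>h$
show that $\lambda_{1,p}\leq(h/p)^p$. Hence the restriction on $p$ in
\cite{M-W} can be removed.

\begin{corollary}
Under the assumptions of Theorem \ref{T2}, $\lambda_{1,p}(M)\leq(2m/p)^p$ for
every $p\geq1$. If $M$ is the universal cover of a compact K\"ahler manifold
and equality holds for one $p$, then $M$ is holomorphically isometric to
$\CH^m$.
\end{corollary}

The exponent in Theorem \ref{T2} is optimal. We have not been able to decide
whether one can take $C(m)=1$.

Let us comment on the method. As in \cite{M1,M2}, we combine the Bochner formula
with an integration by parts for the complex Hessian. As in \cite{M-W}, we
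weight both by a power of the gradient. Those papers work with harmonic
functions, which do not detect the volume growth. The distance function does,
but its Laplacian has no lower bound, and this ruins the combined identity. We
use instead a function $\xi$ that is almost a distance function where
$\Delta\xi$ exceeds a threshold $\eta$ slightly below $2m$, while
$e^{-\eta\xi}$ is almost harmonic elsewhere. The equation for $\xi$ is a
penalized gradient constraint problem, of the kind studied by Evans \cite{E}.

\section{Proof of Theorem \ref{T2}}

We begin with the notation. In this section $C$ and $\delta$ are positive
constants that depend only on $m$ and may change from line to line. Put
\[
n=2m-2,\qquad k=2m^2-1,\qquad \eta=2m-\frac1{m+1}.
\]
For small $\mu,\eps>0$ we consider the equation
\begin{equation}\label{eq}
\Delta\xi=\beta(|\nabla\xi|^2),\qquad
\beta(w)=\begin{cases}\eta w-\mu(1-w),&0\leq w\leq1,\\
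\eta+(w-1)/\eps,&w\geq1.\end{cases}
\end{equation}
Since $\beta$ is Lipschitz, a solution that lies in $W^{2,p}_{loc}$ for all
$p<\infty$ also lies in $W^{3,p}_{loc}\cap C^2$. It is smooth where
$|\nabla\xi|>1$. We write
\begin{gather*}
w=|\nabla\xi|^2,\qquad H=\Delta\xi,\qquad U=\nabla^2\xi,\\
S=\tfrac12\big(U+U(J\cdot,J\cdot)\big),\qquad T=H\nabla\xi-2S(\nabla\xi).
\end{gather*}
The K\"ahler identity $\xi_{\alpha\bar\beta\beta}=\xi_{\beta\bar\beta\alpha}$
says that $2\dv S=dH$. This and the Bochner formula give, almost everywhere,
\begin{equation}\label{ids}
\dv T=H^2-2|S|^2,\qquad
\tfrac12\Delta w\geq|U|^2+\langle\nabla H,\nabla\xi\rangle-2(m+1)w.
\end{equation}

We combine these with three weights $P,Q,G$, which are functions of $w$. For
$w\geq1$ let $y=\beta(w)-2m$ and
\[
P=m+(m+1)y,\qquad Q=1,\qquad G=4+my+\frac{m+1}2y^2.
\]
For $w\leq1$ let
\[
P=(m-1)w^k,\qquad Q=w^k,\qquad G=G_1+\gamma(1-w^{k+1}),
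\]
with the positive constants
\begin{gather*}
G_1=3+\frac3{2(m+1)},\qquad D_0=m+\frac{m+1}n,\qquad
\theta=\frac{2m+1}{(m+1)D_0},\\
\Lambda_0=\frac{m(\eta-1)}{D_0}=n-\theta,\qquad
\gamma=\frac{m-1+(2m-1)\Lambda_0}{2m}.
\end{gather*}
The two definitions agree at $w=1$, where $y=-1/(m+1)$, so the weights are
locally Lipschitz. Note that $P\geq0$ and $G\geq3$. Define
\[
X=G\nabla\xi-\tfrac12P\nabla w+QT,\qquad
\Phi_s=\dv X-s\langle X,\nabla\xi\rangle .
\]

Where $w>0$, let $\nu=\nabla\xi/|\nabla\xi|$ and
$U_0=g-\nu\otimes\nu+J\nu\otimes J\nu$. A Busemann function of $\CH^m$ has
$w=1$ and $U=U_0$. We measure the deviation from this by
\[
\cE=(1-w)_++Q\,|U-U_0|^2,
\]
with $\cE=1$ where $w=0$. The main point is the following pointwise inequality.

\begin{lemma}\label{L1}
There is $\mu=\mu(m)\in(0,\frac1{8m+4}]$ such that the following holds for
$0<\eps\leq\eps_0(m)$. If $\xi$ solves (\ref{eq}) on an open set and
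$H\leq2m+1$, then almost everywhere, for all $s\in[2m,2m+1]$,
\[
\Phi_s\leq-\delta(\cE+s-2m)+C\eps,\qquad |X|\leq C\big(1+\sqrt{\cE}\big).
\]
\end{lemma}

\noindent\textbf{Proof.} The hypothesis gives $w\leq1+2\eps$ and $P\leq CQ$,
and the bound on $|X|$ follows. Since $\Phi_s$ is affine in $s$, it is enough
to treat $s=2m$ and $s=2m+1$. Where $w=0$ we have
$\Phi_s=G(0)\beta(0)\leq-3\mu$, so assume $w>0$. Almost everywhere on
$\{w=1\}$ we have $\nabla w=\nabla H=0$, so there we may use the left
derivatives of $\beta,P,Q,G$.

Let $\mathcal H=\{\nu,J\nu\}^\perp$, which has dimension $n$. Put
\begin{gather*}
b=U(\nu,\nu),\qquad t=U(J\nu,J\nu),\qquad q=U(\nu,J\nu),\qquad
\Lambda=\mathrm{tr}_{\mathcal H}U,\\
a(Y)=U(\nu,Y),\qquad c(Y)=U(J\nu,JY)\qquad(Y\in\mathcal H),
\end{gather*}
and let $U^\circ,S^\circ$ be the trace-free parts of the restrictions of $U,S$
to $\mathcal H$. Then $H=b+t+\Lambda$ and
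\begin{align*}
|U|^2&=b^2+t^2+\Lambda^2/n+2q^2+2|a|^2+2|c|^2+|U^\circ|^2,\\
H^2-2|S|^2&=2H\Lambda-(1+2/n)\Lambda^2-2|a+c|^2-2|S^\circ|^2.
\end{align*}
Moreover $\nabla w=2\sqrt w\,(b\nu+qJ\nu+a)$ and
$T=\sqrt w\,(\Lambda\nu-a-c)$. In particular
$\langle X,\nabla\xi\rangle=w(G-Pb+Q\Lambda)$. Using (\ref{ids}) and
$\nabla H=\beta'\nabla w$, and discarding $-2Q|S^\circ|^2$, we obtain
$\Phi_s\leq\Sigma_s-N$, where
\begin{align}
\Sigma_s={}&G(H-sw)+wb\,(2G'-2P\beta'+sP)-2wP'b^2+2wQ'b\Lambda\nonumber\\
&+P\big(2(m+1)w-b^2-(H-b-\Lambda)^2-\Lambda^2/n\big)\label{Sig}\\
&+Q\big(2H\Lambda-(1+2/n)\Lambda^2-sw\Lambda\big),\nonumber\\
N={}&P\big(2q^2+2|a|^2+2|c|^2+|U^\circ|^2\big)+2wP'(q^2+|a|^2)\nonumber\\
&+2Q|a+c|^2+2wQ'\langle a,a+c\rangle.\nonumber
\end{align}
We have
\begin{equation}\label{N}
N\geq\delta Q\big(q^2+|a|^2+|c|^2+|U^\circ|^2\big).
\end{equation}
For $w>1$ this is clear, because $P\geq1$, $P'>0$ and $Q'=0$. For $w\leq1$ the
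terms in $a$ and $c$ add up to
\[
2w^k\big(2m^3|a|^2+(2m^2+1)\langle a,c\rangle+m|c|^2\big),
\]
which is positive definite since $(2m^2+1)^2<8m^4$. It remains to estimate
$\Sigma_s$.

\medskip\noindent\emph{The case $w>1$.} Here $y=H-2m\in[-\frac1{m+1},1]$,
$G'=P\beta'$ and $P'=(m+1)/\eps$. The terms of (\ref{Sig}) that contain $b$ are
\[
Pb\,(sw+2H-2\Lambda)-2Pb^2-\frac{2(m+1)w}{\eps}b^2
\leq-2b^2+C\eps(1+\Lambda^2).
\]
Replacing $w$ by $1$ in the other terms costs at most $C\eps(1+|\Lambda|)$.
With $\sigma=\Lambda-n$ we get
\begin{equation}\label{up}
\Sigma_s\leq\Psi-(s-2m)(G+n+\sigma)-2b^2+C\eps(1+\sigma^2),
\end{equation}
where
\[
\Psi=yG+P\big(2(m+1)-(H-\Lambda)^2-\Lambda^2/n\big)
+2H\Lambda-(1+2/n)\Lambda^2-2m\Lambda .
\]
Set $D=P+1+(P+2)/n$. Substituting $H=n+2+y$ and $\Lambda=n+\sigma$ gives
\begin{align}
\Psi&=y(G-4P+2n)-Py^2+2\sigma\big(P-m+y(P+1)\big)-D\sigma^2\nonumber\\
&=-(m+1)\Big(4+\frac y2\Big)y^2+2(m+1)(2+y)\,y\sigma-D\sigma^2.\label{Psi}
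\end{align}
Since $P+1=(m+1)(1+y)$, we have
\begin{align*}
\Big(4+\frac y2\Big)D-(m+1)(2+y)^2
&=(m+1)\frac{y(1-y)}2+\Big(4+\frac y2\Big)\frac{P+2}n\\
&\geq-\frac23+\frac{23}6\cdot\frac12>0 .
\end{align*}
Therefore
\begin{equation}\label{neg}
\Psi\leq-\delta(y^2+\sigma^2).
\end{equation}
As a function of $\sigma$, $\Psi$ has its maximum at
$\sigma_*=(m+1)y(2+y)/D$. We have $D\geq2$ and $-1\leq\sigma_*\leq C$, so
\[
\Psi-(G+n+\sigma)\leq-2(\sigma-\sigma_*)^2-(\sigma-\sigma_*)-4
\leq-3-(\sigma-\sigma_*)^2.
\]
Thus, for small $\eps$ and both values of $s$, (\ref{up}) gives
\[
\Sigma_s\leq-\delta\big(y^2+\sigma^2+b^2+s-2m\big)+C\eps.
\]
As $t-2=y-b-\sigma$, this and (\ref{N}) prove the lemma in this case.

\medskip\noindent\emph{The case $0<w\leq1$.} We regard (\ref{Sig}) as a
function of $w,b,\Lambda$ and first evaluate it for $\mu=0$, that is, with
$H=\eta w$ and $\beta'=\eta$. The constant $\gamma$ was chosen so that
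\[
2G'-2P\beta'+2mP=-2w^k\big(m(2m-1)\Lambda_0+(m-1)\eta\big).
\]
Put $z=\Lambda-\Lambda_0w$. The terms of $\Sigma_{2m}$ that contain $b$ are then
\[
w^k\big(-4m^2(m-1)b^2+2m(2m-1)bz\big),
\]
and the other terms are
\[
-\frac{wG}{m+1}+w^k\big(2(m^2-1)w-(m-1)\eta^2w^2
+2D_0\Lambda_0w\Lambda-D_0\Lambda^2\big).
\]
Completing the square, we find
\begin{equation}\label{low}
\Sigma_{2m}=wf(w)-w^k\Theta,
\end{equation}
where, with $E=(m-1)\eta^2-D_0\Lambda_0^2-\gamma/(m+1)$,
\begin{align*}
f(w)&=2(m^2-1)w^k-Ew^{k+1}-\frac{G_1+\gamma}{m+1},\\
\Theta&=4m^2(m-1)b^2-2m(2m-1)bz+D_0z^2.
\end{align*}
The form $\Theta$ is positive definite, since its determinant is $m^2(2m+1)$.

We claim that $f\leq f(1)<0$ on $[0,1]$. At $w=1$ and $b=0$, the expression
(\ref{low}) coincides with $\Psi$ at $y=-1/(m+1)$. Hence $f(1)$ is the maximum
over $\sigma$ of (\ref{Psi}) for this $y$. It is negative by (\ref{neg}), and
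explicitly
\[
(m+1)f(1)=-4+\frac1{2(m+1)}+(2m+1)\theta.
\]
Now $\gamma\geq2m-\frac52-\theta$ and $m+\frac2{m+1}\geq\frac83$. Also
$D_0\leq\frac74m$, which gives $2m\theta\geq\frac{40}{21}$. It follows that
\begin{align*}
(m+1)\big(2(m^2-1)-E\big)&=(m+1)f(1)+G_1+\gamma\\
&\geq2m-\frac72+\frac2{m+1}+2m\theta\ \geq\ m+\frac{15}{14}.
\end{align*}
So $2(m^2-1)-E>1$. Since $k+1=2m^2$, this implies $(k+1)E<2k(m^2-1)$. Hence
$f'\geq0$ on $[0,1]$, and the claim follows.

For the other value of $s$ we have
\[
\Sigma_{2m+1}=\Sigma_{2m}-w(G+\Lambda_0w^{k+1})+w^{k+1}\big((m-1)b-z\big).
\]
The Schwarz inequality for $\Theta$ gives
$((m-1)b-z)^2\leq\frac{m^2-1}{2m^2}\Theta$. So the last term is at most
$w+\frac12w^k\Theta$, and $\Sigma_{2m+1}\leq wf(w)-\frac12w^k\Theta$. We have
shown that for $\mu=0$ and both values of $s$,
\[
\Sigma_s\leq-\delta w-\delta w^k(b^2+\Lambda^2).
\]

When $\mu>0$, $H$ changes by $-\mu(1-w)$ and $\beta'$ changes by $\mu$. Then
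(\ref{Sig}) changes by at most
\[
-\mu G(1-w)+C\mu w^k(1+|b|+|\Lambda|).
\]
We fix $\mu=\mu(m)$ so small that the second term is absorbed. Since $G\geq3$,
we get $\Sigma_s\leq-\delta\big(1+w^k(b^2+\Lambda^2)\big)$ with a new $\delta$.
Together with (\ref{N}) and $t=H-b-\Lambda$, this gives
$\Phi_s\leq-\delta(1+Q|U|^2)$, which implies the assertion.
\hfill\textbf{Q.E.D.}

\medskip
From now on $\mu$ is fixed. Let $A\subset M$ be a nonempty compact set and let
$d=d(\cdot,A)$.

\begin{lemma}\label{L2}
There is $L=L(m)>2$ such that, for $0<\eps\leq\eps_0(m)$, equation (\ref{eq})
has a solution on $\Omega=\{d>L\}$ with
\begin{gather}
H\leq2m+1-\mu,\qquad|\nabla\xi|\leq1+\eps,\label{grad}\\
\delta(d-L-1)_+\leq\xi\leq(1+\eps)d+2L.\label{size}
\end{gather}
\end{lemma}

\noindent\textbf{Proof.} Laplacians of distance functions are understood in the
barrier sense and are bounded above by the Riemannian comparison theorem.

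Exhaust $\{d>1\}$ by relatively compact open sets $\Omega_j$ with smooth
boundary. We use the standard sub- and supersolution theorem \cite{A-C}: if the
nonlinearity is locally Lipschitz and grows at most quadratically in the
gradient, then the Dirichlet problem has a solution, in $W^{2,p}$ for all
$p<\infty$, between any ordered pair of smooth sub- and supersolutions. Since
$\beta\geq\beta(0)=-\mu$, such a pair is given by $0$ and the solution of
$\Delta v=-\mu$, $v|_{\partial\Omega_j}=0$. We obtain a solution $\xi_j\geq0$
of (\ref{eq}) on $\Omega_j$ with zero boundary values.

At an interior maximum of $\xi_j-2d$ we would have $|\nabla\xi_j|=2$ and
$\beta(4)\leq C$. This is false for small $\eps$, so $\xi_j\leq2d$.

Let $x\in\Omega$, and let $j$ be so large that
$\overline{B_x(L-1)}\subset\Omega_j$. Take a radial cut-off function
$0\leq\phi\leq1$ supported in this ball, with $\phi(x)=1$,
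$|\nabla\phi|^2\leq C\phi/L^2$ and $\Delta\phi\geq-C/L$. Let $Z$ be the maximum
of $\phi H$, where $H=\Delta\xi_j$, and suppose that $Z>2m$. Near the maximum
point $w=1+\eps(H-\eta)$, so (\ref{ids}) gives
\[
\frac\eps2\Delta H\geq\frac{H^2}{2m}+\langle\nabla H,\nabla\xi_j\rangle-2(m+1)w.
\]
At that point $\phi\nabla H=-H\nabla\phi$, $\phi\Delta H\leq CH/L$ and
$\phi w\leq1+\eps Z$. Multiplying by $\phi^2$, we get
\[
\frac{Z^2}{2m}\leq2(m+1)(1+\eps Z)+\frac CL\,Z\sqrt{1+\eps Z}.
\]
Since $(2m+1-\mu)^2>4m(m+1)+\frac12$, this forces $Z\leq2m+1-\mu$ when $L$ is
large and $\eps$ is small. Then $w(x)\leq1+2\eps$ by (\ref{eq}).

By interior elliptic estimates, a subsequence of $\xi_j$ converges in
$C^2_{loc}(\Omega)$ to a solution $\xi$. It satisfies (\ref{grad}) and
$0\leq\xi\leq2d$. Integrating (\ref{grad}) along a shortest geodesic to $A$
gives the upper bound in (\ref{size}).

For the lower bound, fix $x\in\Omega$ and let $\rho=\sqrt{1+d(x,\cdot)^2}-1$.
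Then $|\nabla\rho|\leq1$ and $\Delta\rho\leq C$. At a local minimum of
$\xi+\delta\rho$ we would have $-C\delta\leq\Delta\xi\leq\beta(\delta^2)$. This
is false for small $\delta$, because $\beta(0)=-\mu$. So for $R<d(x)-L$ the
minimum of $\xi+\delta\rho$ over $\overline{B_x(R)}$ is attained on the
boundary, and $\xi(x)\geq\delta(R-1)$.\hfill\textbf{Q.E.D.}

\medskip
We now integrate the inequality of Lemma \ref{L1}. Let
$\chi=\min\{1,(d-L-1)_+\}$, and let $V_A$ be the volume of $\{d\leq L+2\}$.

First we check that
\begin{equation}\label{fin}
\int_M\chi\,e^{-(2m+1)\xi}<\infty.
\end{equation}
By (\ref{eq}) and (\ref{grad}) we have $H\leq(2m+1)w-\mu$. Let
$\phi=(e^{-(2m+1)\xi}-\kappa)_+$ with $\kappa>0$. By (\ref{size}), $\chi\phi$
has compact support in $\Omega$. Integration by parts gives
\[
\int_M\chi\phi H\geq(2m+1)\int_M\chi\phi\,w-2V_A.
\]
Hence $\mu\int_M\chi\phi\leq2V_A$, and (\ref{fin}) follows as $\kappa\to0$.

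Next, fix $\tau\geq0$ and $s_0\in[2m,2m+1]$. Define on $\Omega$
\[
\psi=e^{-s_0\xi-(2m+1-s_0)(\xi-\tau)_+},\qquad
s=\begin{cases}s_0&\text{where }\xi<\tau,\\2m+1&\text{where }\xi\geq\tau.
\end{cases}
\]
Then $\dv(\psi X)=\psi\Phi_s$ almost everywhere, $\psi\leq1$, and $\chi\psi$ is
integrable by (\ref{fin}). Let $\varphi=\chi\min\{1,(R-d)_+\}$. Integrating
against $\varphi^2$ and using Lemma \ref{L1}, we get
\[
\delta\int_M\varphi^2\psi\,(\cE+s-2m)\leq C\eps\int_M\varphi^2\psi
+C\int_M\psi\,\varphi|\nabla\varphi|\big(1+\sqrt{\cE}\big).
\]
We absorb the term with $\sqrt{\cE}$ by the Schwarz inequality and let
$R\to\infty$. For some $C_1=C_1(m)$ this gives
\[
\int_M\chi^2\psi\,(\cE+s-2m)\leq C_1\eps\int_M\chi^2\psi+CV_A.
\]
Choose $s_0=s_\eps:=2m+2C_1\eps$, which is at most $2m+1$ for small $\eps$.
Then
\begin{equation}\label{main}
\int_M\chi^2\psi\,(\cE+s-2m)\leq CV_A,
\end{equation}
with $C$ independent of $\eps$ and $\tau$.

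In particular, the set $\{d\geq L+2,\ \tau\leq\xi\leq\tau+1\}$ has volume at
most $Ce^{s_\eps\tau}V_A$. Sum this over the integers
$0\leq\tau\leq(1+\eps)R+2L$, use (\ref{size}), and let $\eps\to0$. We conclude
that
\[
Vol\{d\leq R\}\leq Ce^{2mR}\,V_A\qquad\text{for all }R\geq0.
\]

Finally, let $r\geq1$ and $A=\{d(x,\cdot)\leq r-1\}$. The Riemannian
Bishop--Gromov inequality gives $V_A\leq CV_x(r)$. Therefore
\[
V_x(R)\leq Ce^{2m(R-r)}V_x(r)\qquad\text{for }1\leq r\leq R.
\]
For $r\leq R\leq1$, the Riemannian inequality gives
$V_x(R)\leq C(R/r)^{2m}V_x(r)$. These two estimates prove Theorem \ref{T2}.
\hfill\textbf{Q.E.D.}

\section{Proof of Theorem \ref{T1}}

Theorem \ref{T2} gives $h(M)\leq2m$, and $h(\CH^m)=2m$. Assume now that $M$ has
a cocompact group of holomorphic isometries and that $h(M)=2m$. Constants may
now depend on $M$. Fix $o\in M$ and take $A=\{o\}$.

We first recall the standard argument showing that
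\begin{equation}\label{div}
\int_Me^{-2md}=\infty.
\end{equation}
Let $v(R)=\sup_xV_x(R)$. By cocompactness, $v(R)\leq V_o(R+C)$ and balls of
radius $1/2$ have volume bounded below. For $R,R'\geq1$, a maximal
$1$-separated subset of $B_x(R)$ thus has at most $Cv(R)$ points. The balls of
radius $R'+1$ about these points cover $B_x(R+R')$, so
$v(R+R')\leq Cv(R)v(R')$. Iterating, we find $Cv(R)\geq e^{hR}$, and
(\ref{div}) follows.

Write $\xi_\eps$ for the function of Lemma \ref{L2} and $\cE_\eps$ for the
corresponding $\cE$. Letting $\tau\to\infty$ in (\ref{main}), we get
\[
\int_{\{d\geq L+2\}}e^{-s_\eps\xi_\eps}\,\cE_\eps\leq C.
\]
Fix $R>0$. Since $|\nabla\xi_\eps|\leq2$, Fubini's theorem gives
\[
\int_{\{d\geq L+2+R\}}e^{-s_\eps\xi_\eps(x)}
\Big(\int_{B_x(R)}\cE_\eps\Big)dx\leq C(R).
\]
On the other hand, (\ref{size}) and (\ref{div}) show that the integral of
$e^{-s_\eps\xi_\eps}$ over the same set tends to infinity as $\eps\to0$. Hence
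there are $\eps_j\to0$ and balls $B_{x_j}(j)\subset\Omega$ such that
\[
\int_{B_{x_j}(j)}\cE_{\eps_j}\to0.
\]

Move the points $x_j$ into a fixed compact set by holomorphic isometries, and
let $u_j$ be the corresponding translate of
$\xi_{\eps_j}-\xi_{\eps_j}(x_j)$. These functions have uniformly bounded
gradient and Laplacian. A subsequence therefore converges in $C^1_{loc}$, and
weakly in $W^{2,2}_{loc}$, to a function $u$ on $M$. The first term of $\cE$
and (\ref{grad}) show that $|\nabla u|=1$. Consequently
$Q(|\nabla u_j|^2)\to1$ locally uniformly, and the second term of $\cE$ shows
that $\nu=\nabla u$ satisfies
\begin{equation}\label{hess}
\nabla_Y\nu=Y-\langle Y,\nu\rangle\nu+\langle Y,J\nu\rangle J\nu .
\end{equation}
By bootstrapping in this equation, $u$ is smooth.

That (\ref{hess}) and bounded curvature force $M$ to be complex hyperbolic goes
back to Li and J.~Wang \cite{L-W2}, and is also the last step in \cite{M2}. We
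include a short proof. Let $Rm$ be the curvature tensor of $M$, and let $Rm_0$
be the parallel tensor, built from $g$ and $J$, of constant holomorphic
sectional curvature $-4$. Differentiating (\ref{hess}) expresses $Rm(Y,Z)\nu$
by a universal formula in $g,J,\nu,Y,Z$. The gradients of Busemann functions of
$\CH^m$ also satisfy (\ref{hess}), so this formula gives $Rm_0(Y,Z)\nu$. Hence
the K\"ahler curvature tensor $W=Rm-Rm_0$ vanishes whenever one of its
arguments is $\nu$ or $J\nu$. By the second Bianchi identity and (\ref{hess}),
\begin{align*}
(\nabla_\nu W)(Y,Z)&=-(\nabla_YW)(Z,\nu)-(\nabla_ZW)(\nu,Y)\\
&=W(Z,\nabla_Y\nu)+W(\nabla_Z\nu,Y)=-2W(Y,Z).
\end{align*}
So $|W|$ is multiplied by $e^{2t}$ when we follow the complete flow of $-\nu$
for time $t$. Since $|W|$ is bounded by cocompactness, $W=0$.

It remains to see that $M$ is simply connected. Any loop can be moved along the
flow lines into a level set of $u$. By (\ref{hess}), the flow of $-\nu$ then
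shrinks its length at least by the factor $e^{-t}$. The injectivity radius of
$M$ is bounded below, so the loop is contractible. Thus $M$ is complete, simply
connected and of constant holomorphic sectional curvature $-4$, and it is
holomorphically isometric to $\CH^m$.\hfill\textbf{Q.E.D.}

\end{document}
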